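\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[body={15cm,22cm},centering]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\Aa}{\boldsymbol a}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Id}{\operatorname{Id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[2]{\medskip\noindent\textit{Step #1.} #2\par\noindent}

\title{A square-root law for the homogenization of waves in arbitrary media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a scalar wave travelling through a medium with bounded measurable coefficients. The available general bounds on the homogenization error integrate a residual in time and grow at least linearly in $t$. We show that the error is in fact controlled by $\sqrt t$ times the oscillation of the correctors on the scale $\sqrt t$. This holds for every coefficient field, without periodicity, stationarity or independence, and it is optimal in all dimensions $d\ge2$ for every growth rate of the correctors. We also prove a counterpart for approximate Bloch waves of any accuracy. For Gaussian media with correlations $|x|^{-\beta}$, it gives homogenization up to times $\e^{-\alpha}$ for all $\alpha<(\beta\wedge d)/(2-\beta\wedge1)$. This at least doubles the exponent of Duerinckx, Gloria, and Ruf for every $\beta$ and $d$.
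\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{General overview}
Fix $d\ge1$, $\lambda\in(0,1]$, and a measurable field $\Aa$ of symmetric matrices on $\R^d$ with
\begin{equation}\label{eq:ell}
\lambda\Id\le\Aa\le\lambda^{-1}\Id.
\end{equation}
Set $L_\e=-\nabla\cdot\Aa(\frac\cdot\e)\nabla$. Given an impulse $f$ and a constant symmetric matrix $\bar\Aa$ satisfying~\eqref{eq:ell}, we compare the solutions of
\begin{equation}\label{eq:wave}
(\partial_t^2+L_\e)u_\e=f,\qquad(\partial_t^2-\nabla\cdot\bar\Aa\nabla)\bar u=f,\qquad u_\e=\bar u=0\quad\text{for $t<0$}.
\end{equation}
If $\bar\Aa$ is the homogenized matrix, they are close on bounded time intervals as $\e\downarrow0$, see~\cite{BFM}. The basic question of long-time homogenization is how long $u_\e$ can be described by this equation, or by a dispersive correction of it.

For periodic media the answer is known. Dispersion sets in at times $\e^{-2}$, as predicted by Santosa and Symes~\cite{SaSy} and proved in~\cite{La,DLS}, and higher-order effective equations reach every power of $\e^{-1}$, see~\cite{BG,ALR,AP,DGR}.

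Beyond periodicity, the theory goes back to Benoit and Gloria~\cite{BG}, who built approximate Bloch waves out of correctors and bounded their \emph{eigendefect}. Duerinckx, Gloria, and Ruf~\cite{DGR} turned this into a two-scale expansion with optimal accuracy on bounded time intervals. In both works, the residual of the expansion is inserted in the energy estimate. At first order, if the correctors grow like $\mu(|x|)$, this bounds the error by
\begin{equation}\label{eq:old}
\e\,t\,\mu(t/\e).
\end{equation}
For Gaussian media with integrable correlations, the expansion of highest order reaches times $\e^{-1/3}$ if $d=1$ and, up to a logarithm, $\e^{-\lfloor d/2\rfloor}$ if $d\ge2$, see~\cite[Theorem~3]{DGR}. Rayleigh's scattering law suggests the much longer time $\e^{-d}$. Sch\"affner and Schweizer~\cite{SS} studied the critical timescale in terms of the growth of correctors, and found it to be $\e^{-1}$ in a one-dimensional i.i.d.\ model with matched impedance. For weak disorder, the scattering time can be reached through square-root cancellations that come from independence, see e.g.~\cite{LS,BDH}.

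We show that no randomness is needed for such a cancellation. In every medium, $t$ can be replaced by $\sqrt t$ in both of its occurrences in~\eqref{eq:old}, so that the time horizon is squared, and the resulting bound is optimal (Theorem~\ref{th:main}). The same gain holds for approximate Bloch waves of any accuracy, after averaging over the frequency (Theorem~\ref{th:bloch}). For Gaussian media, this reduces the long-time problem to a fluctuation estimate for a coercive elliptic equation, which we can treat for every decay rate of correlations (Theorem~\ref{th:gauss}).

The closest precedent that we know of is in scattering theory. Denisov~\cite{De1,De2} considered decaying perturbations of the Laplacian on $\R^3$ of the form $V=\nabla\cdot Q$. He obtained absolutely continuous spectrum, and wave operators for $\partial_t^2-\nabla\cdot(1+V)\nabla$, when $Q$ and its first derivatives (up to order two for the wave equation) are square-summable over spherical shells. The idea that a perturbation in divergence form should only count through its square, and that complex frequencies reveal this, comes from these works and from the one-dimensional sum rules of Deift and Killip~\cite{DK}. Here the perturbation is rough, has size one and does not decay. We also borrow Alinhac's ghost weight~\cite{Al} from nonlinear wave equations, and the factorization by a Bloch wave from periodic homogenization, see e.g.~\cite{AlPi}.

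The results are stated in Section~\ref{sec:results}, and the mechanism is explained in Section~\ref{sec:idea}. The three theorems are proved in Sections~\ref{sec:geom}, \ref{sec:spec}, and~\ref{sec:random}.

\subsection*{Notation}
\begin{itemize}
\item We write $D=(\partial_t,\nabla)$, $\dot w=\partial_tw$, $\langle x\rangle=(1+|x|^2)^{1/2}$, $\hat x=x/|x|$, and $\|\cdot\|=\|\cdot\|_{L^2(\R^d)}$. Balls are denoted by $B_r(x)$, with $B_r=B_r(0)$ and $B=B_1$.
\item Repeated indices are summed, and $(\nabla\cdot\sigma)_j=\partial_l\sigma_{jl}$ for a matrix field $\sigma$.
\item The constants $c,C$ and those in $\lesssim$ depend only on $d,\lambda$, unless stated otherwise.
\end{itemize}

\subsection{Main results: the square-root law}\label{sec:results}

\subsubsection{Deterministic setting}
We call \emph{correctors} any real, locally bounded functions $\phi_i\in H^1_{\rm loc}$ and skew-symmetric matrix fields $\sigma_i\in L^\infty_{\rm loc}$, $1\le i\le d$, such that
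\[\Aa(e_i+\nabla\phi_i)=\bar\Aa e_i+\nabla\cdot\sigma_i.\]
Their oscillation on the scale $r$ inside $B_R$ is
\[\mu(r,R):=\operatorname*{ess\,sup}\big\{|(\phi,\sigma)(x)-(\phi,\sigma)(y)|:x,y\in B_R,\ |x-y|\le r\big\}.\]
The homogenization error in the energy norm is
\[\mathcal E_\e(t):=\|\partial_t(u_\e-\bar u)(t)\|+\big\|\nabla u_\e(t)-(e_i+\nabla\phi_i)(\tfrac\cdot\e)\,\partial_i\bar u(t)\big\|.\]

\begin{theorem}\label{th:main}
Let $f\in C_c^\infty((0,1)\times B)$ be real-valued.
\begin{enumerate}
\item[(i)] For every coefficient field satisfying~\eqref{eq:ell}, every choice of correctors, and all $\e>0$ and $t\ge1$,
\begin{equation}\label{eq:main}
\mathcal E_\e(t)\le C\,\e\sqrt t\;\mu\Big(\frac{\sqrt t}\e,\frac{Ct}\e\Big)\,\|f\|_{H^3(\R\times\R^d)}.
\end{equation}
\item[(ii)] Let $d\ge2$, $\lambda=\frac12$, and $\bar\Aa=\Id$. Assume that $f$ is radial in $x$ and that $\bar u\not\equiv0$ for $t>1$. There are $c,t_0>0$, depending only on $d,f$, with the following property. For every concave nondecreasing $\mu_*:\R^+\to\R^+$ and all $\e>0$, $t\ge t_0$, there is a smooth coefficient field with correctors such that $\mu(\cdot,\infty)\le\mu_*$ and
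\[\mathcal E_\e(t)\ge c\min\big\{1,\ \e\sqrt t\,\mu_*(\sqrt t/\e)\big\}.\]
\end{enumerate}
\end{theorem}

If $\mu(r,\infty)\lesssim r^\gamma$ for $r\ge1$, with $0\le\gamma<1$, then~\eqref{eq:old} gives homogenization for $t\ll\e^{-(1-\gamma)/(1+\gamma)}$. Theorem~\ref{th:main} gives it for
\[t\ll\e^{-2\frac{1-\gamma}{1+\gamma}},\]
and no longer time is possible uniformly in this class when $d\ge2$. In particular, bounded first-order correctors are enough to reach all times $t\ll\e^{-2}$, as in the periodic case.

The estimate also applies to each realization of a random medium. For instance, for stationary fields with a finite range of dependence in dimension $d\ge2$, the corrector bounds of~\cite{AKM,GO}, local H\"older estimates and the Borel--Cantelli lemma give $\mu(R,R)=O(R^\kappa)$ almost surely for every $\kappa>0$. Hence, almost surely, $\mathcal E_\e(t)=O(\e^{1-\kappa}\sqrt t)$ for every $\kappa>0$, uniformly in $1\le t\le\e^{-2}$.

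\subsubsection{Higher-order setting}
Beyond times $\e^{-2}$, dispersion has to be included, and it is natural to work with approximate Bloch waves. In the next statement the wavelength is of order one, so $\e$ does not appear. We fix a real $\zeta\in C_c^\infty(B_{1/2})$ with $\|\zeta\|=1$, and we set $\zeta_R=R^{-d/2}\zeta(\frac\cdot R)$ and $\mathbb D=\{\nu\in\C:|\nu-2|<\frac32\}$.

\begin{theorem}\label{th:bloch}
There is $c_0=c_0(d,\lambda)>0$ such that the following holds. Let $L=-\nabla\cdot a\nabla$ with $a$ symmetric and satisfying~\eqref{eq:ell}. Let $e$ be a unit vector, $R\ge T\ge1$, and $\eta\le c_0$. Consider a measurable family $(\Lambda_\nu,\Phi_\nu)_{\nu\in[1,3]}$, with $\frac\lambda2\le\Lambda_\nu\le\frac{18}\lambda$, $\Phi_\nu\in H^1(B_R;\C)$, and $L\Phi_\nu\in L^\infty(B_R)$. Assume that in $B_R$
\begin{align*}
|\Phi_\nu|^2&=1+n,\\
\Im(\bar\Phi_\nu\,a\nabla\Phi_\nu)&=\nu e+\nabla\cdot\Sigma+g,\\
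\Re\big(\bar\Phi_\nu(L-\Lambda_\nu)\Phi_\nu\big)&=e\cdot\nabla\chi+\nabla\cdot Q+E,
\end{align*}
with $\Sigma$ skew-symmetric. Assume that the real fields $n,\Sigma,g,\chi,\nabla\chi,Q,E$ extend to holomorphic functions of $\nu\in\mathbb D$ with values in $L^\infty(B_R)$, and that on $\mathbb D\times B_R$
\begin{equation}\label{eq:hyp}
|n|+|\Sigma|\le c_0,\qquad|\chi|+\sqrt T\,\big(|\nabla\chi|+|g|+|Q|\big)+T|E|\le\eta.
\end{equation}
Then
\[\int_{5/4}^{11/4}\sup_{|t|\le T}\big\|\big(e^{-it\sqrt L}-e^{-it\sqrt{\Lambda_\nu}}\big)(\zeta_R\Phi_\nu)\big\|^2\,d\nu\,\lesssim\,\eta^2+(T/R)^2.\]
\end{theorem}

The model case is $a=\Id$ and $\Phi_\nu=e^{i\nu e\cdot x}$, where all the error fields vanish. If $\chi=0$, $|g|+|Q|\le\delta$, and $|E|\le\delta^2$, then the approximate Bloch waves are accurate for $t\ll\delta^{-2}$, whereas Duhamel's formula with an eigendefect of size $\delta$ only reaches $t\ll\delta^{-1}$. The average over $\nu$ is natural, since Bragg reflection can open a spectral gap of width $\delta$.

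\subsubsection{Random setting}
As in~\cite{DGR}, we say that $\Aa$ is \emph{Gaussian with parameter $\beta>0$} if $\Aa=h(G)$, where $h$ is Lipschitz and $G$ is a centered stationary vector-valued Gaussian field whose covariance is $O(\langle x\rangle^{-\beta})$. The contrast $\lambda$ is arbitrary, and $\bar\Aa$ now denotes the homogenized matrix. We set
\[\alpha_*:=\frac{\beta\wedge d}{2-\beta\wedge1}.\]

\begin{theorem}\label{th:gauss}\
\begin{enumerate}
\item[(i)] Let $\Aa$ be Gaussian with parameter $\beta$. There is a deterministic real even polynomial $P(\xi)=\xi\cdot\bar\Aa\xi+O(|\xi|^4)$, of degree less than $2+\beta\wedge d$, such that the Fourier multiplier $\bar L_\e$ with symbol $\e^{-2}|P(\e\xi)|$ satisfies, for all $0<\alpha<\alpha_*$ and $u^\circ\in L^2(\R^d)$,
\[\lim_{\e\downarrow0}\ \sup_{|t|\le\e^{-\alpha}}\E\big\|e^{-it\sqrt{L_\e}}u^\circ-e^{-it\sqrt{\bar L_\e}}u^\circ\big\|^2=0.\]
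The rate is algebraic if $\widehat{u^\circ}$ is bounded and compactly supported in $\R^d\setminus\{0\}$.
\item[(ii)] For $\beta\le1$, the exponent $\alpha_*$ is optimal. More precisely, if $G$ is scalar with covariance $\langle x\rangle^{-\beta}$ and $\Aa=(1+\frac12\tanh G)\Id$, then for all $u^\circ\ne0$,
\[\liminf_{\e\downarrow0}\ \sup_{0\le t\le\e^{-\alpha_*}}\E\big\|e^{-it\sqrt{L_\e}}u^\circ-\E[e^{-it\sqrt{L_\e}}u^\circ]\big\|^2>0.\]
\end{enumerate}
\end{theorem}

The absolute value in the symbol only affects frequencies of order $\e^{-1}$ and above, and $\bar L_\e=-\nabla\cdot\bar\Aa\nabla$ if $\beta\wedge d\le2$. By Duhamel's formula, (i) also describes $\partial_tu_\e$ and $\sqrt{L_\e}u_\e$ for any $f\in L^1(\R^+;L^2(\R^d))$. With $b=\beta\wedge d$, the exponents of the time horizon compare as follows:
\[\begin{array}{l|ccc}
&b\le1&1\le b\le2&b\ge2\\\hline
\text{\cite[Theorem 3]{DGR}}&b/(4-b)&b/(4-b)&\text{at most }b/2\\
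\text{Theorem~\ref{th:gauss}}&b/(2-b)&b&b
\end{array}\]
For $b>1$, the time $\e^{-\alpha_*}$ is the mean free time predicted by the Born approximation, but we do not prove that homogenization fails beyond it. Unlike~\cite{DGR}, we only treat scalar equations.

\subsection{Origin of the square root}\label{sec:idea}
The bound~\eqref{eq:old} allows the waves scattered at different times to add up coherently. However, $\bar u$ is a short pulse that travels at the largest effective speed. A scattered wave falls behind it and does not meet it again, so that energies add up rather than amplitudes. The exception is scattering by an angle smaller than $t^{-1/2}$, which is caused by heterogeneities wider than the Fresnel scale $\sqrt t$.

To use this, we measure the energy flux through the corrected fronts $\{t-\tau(x)=\text{const}\}$, where $\tau$ is the two-scale expansion of the homogenized travel time. This flux is
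\[\Dc w\cdot a\Dc w+(1-\nabla\tau\cdot a\nabla\tau)\,\dot w^2,\qquad\Dc:=\nabla+\nabla\tau\,\partial_t.\]
The second term has size one and no sign, because the local wave speed can exceed the homogenized one. But $\nabla\tau\cdot a\nabla\tau-1$ is essentially the divergence of a small field, and \emph{on time-independent fields, $\nabla$ coincides with the tangential derivative $\Dc$}. An integration by parts along the front therefore lets the first term absorb the second.

For Theorem~\ref{th:bloch}, the weight is replaced by an approximate Bloch wave at a complex frequency, which automatically follows the dispersion of the pulse.

\section{Geometric approach and ghost weight estimate}\label{sec:geom}
This section contains the proof of Theorem~\ref{th:main}.

\subsection{Corrected travel time and null structure}
Fix $T\ge1$, normalize $\|f\|_{H^3}=1$, and set
\[a:=\Aa(\tfrac\cdot\e),\qquad\delta:=\e\mu\big(\tfrac{\sqrt T}\e,\tfrac{CT}\e\big),\qquad\eta:=\delta\sqrt T.\]
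For $t\le T$ and $C$ large, $u:=u_\e$ and $\bar u$ are supported in $B_{CT/4}$, and we only work in $B_{CT/2}$. We subtract from $\e(\phi,\sigma)(\frac\cdot\e)$ its convolution with a smooth probability density on the scale $\sqrt T$, and we denote the result again by $(\phi,\sigma)$. The gradient of the convolution is $O(\delta T^{-1/2})$, so
\begin{equation}\label{eq:cor}
a(e_i+\nabla\phi_i)=\bar\Aa e_i+\nabla\cdot\sigma_i+g_i,\qquad|\phi|+|\sigma|+\sqrt T\,|g|\lesssim\delta.
\end{equation}
Let $\Mc:=1+|\nabla\phi|$. Testing $\nabla\cdot(a(e_i+\nabla\phi_i)-g_i)=0$ with $\phi_iv^2$ gives, for compactly supported $v\in H^1$,
\begin{equation}\label{eq:cacc}
\|\Mc v\|\lesssim(1+\delta)\|v\|+\delta\|\nabla v\|.
\end{equation}
The usual energy estimates then give $\mathcal E_\e(T)\lesssim1+\delta$. This proves~\eqref{eq:main} if $\eta\ge1$, so we assume from now on that $\eta\le1$.

For smooth $h$, let $h^\sharp:=h+\phi_i\partial_ih$. By~\eqref{eq:cor},
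\begin{equation}\label{eq:flux}
a\nabla h^\sharp=\bar\Aa\nabla h+\nabla\cdot(\sigma_i\partial_ih)+\mathcal Rh,\qquad\mathcal Rh:=(a\phi_i-\sigma_i)\nabla\partial_ih+g_i\partial_ih,
\end{equation}
and the middle term is divergence-free. We define
\[\varphi:=(1+x\cdot\bar\Aa^{-1}x)^{1/2},\qquad p:=\nabla\varphi,\qquad\tau:=\varphi^\sharp,\qquad\bar\Dc:=\nabla+p\,\partial_t,\qquad\Dc:=\nabla+\nabla\tau\,\partial_t.\]
Note that $p\cdot\bar\Aa p=1-\varphi^{-2}$, $|\nabla p|\lesssim\varphi^{-1}$, $|\tau-\varphi|\lesssim1$, and $|\nabla\tau|\lesssim\Mc$.

We first recall that $\bar u$ is concentrated near the light cone. This is a standard consequence of Klainerman's method~\cite{Kl}.

\begin{lem}\label{lem:free}
For all $t\ge0$ we have $\|D^j\bar u\|\lesssim1$ for $1\le j\le4$, and
\[\|\langle t-\varphi\rangle D^{j+1}\bar u\|+\langle t\rangle\|\bar\Dc D^j\bar u\|\lesssim1\qquad\text{for $j=1,2$}.\]
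\end{lem}

\begin{proof}
After a linear change of variables, $\bar\Aa=\Id$. Let $\Gamma$ be the family made of $S=t\partial_t+x\cdot\nabla$, $K=t\nabla+x\partial_t$, and the rotations. With $r=|x|$, we have $(t\pm r)(\partial_t\pm\partial_r)=S\pm\hat x\cdot K$, and the angular gradient of a function $h$ is bounded by $C|\Gamma h|/(t+r)$. Hence
\[|t-r||Dh|+t|(\nabla+\hat x\partial_t)h|\lesssim|\Gamma h|.\]
The commutator of each $\Gamma$ with the wave operator is a multiple of that operator. The energy estimate therefore gives $\|\Gamma D^j\bar u\|\lesssim1$ for $j=1,2$, as well as the bounds on $D^j\bar u$. We conclude using $|\varphi-r|\le1$, $|p-\hat x|\lesssim\varphi^{-2}$, and $\langle t\rangle\lesssim\varphi\langle t-\varphi\rangle$.
\end{proof}

The next proposition contains the two cancellations on which the proof rests. We set $\gamma(t):=\langle t\rangle^{-1}+T^{-1/2}$, so that $\int_0^T\gamma\lesssim\sqrt T$, and we write $\Dc\cdot Y:=\nabla\cdot Y+\nabla\tau\cdot\dot Y$.

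\begin{prop}\label{prop:null}\
\begin{enumerate}
\item[(i)] There are time-independent fields $Q,E$ such that
\[\nabla\tau\cdot a\nabla\tau\le1+\nabla\cdot Q+E,\qquad|Q|\lesssim\delta\Mc,\qquad|E|\lesssim\delta(\varphi^{-1}+T^{-1/2})\Mc,\]
and $|\nabla\cdot Q|\lesssim\Mc^2$.
\item[(ii)] The error $w:=u-\bar u^\sharp$ satisfies $(\partial_t^2-\nabla\cdot a\nabla)w=\Dc\cdot Y+F_0+\nabla\cdot F_1$ for $t\le T$, where
\[\big\|\langle t-\tau\rangle(|Y|+|\dot Y|)\big\|\lesssim\delta,\qquad\|F_0\|+\|F_1\|+\|\dot F_1\|\lesssim\delta\gamma(t).\]
\end{enumerate}
\end{prop}

\subsection{Proof of Proposition~\ref{prop:null}}
Set $\theta:=\phi_ip_i$, $\Sigma:=\sigma_ip_i$, and $\varrho:=\mathcal R\varphi$. By~\eqref{eq:flux},
\[\nabla\tau=p+\nabla\theta,\qquad a\nabla\tau=q+\varrho,\qquad q:=\bar\Aa p+\nabla\cdot\Sigma,\qquad|\varrho|\lesssim\delta(\varphi^{-1}+T^{-1/2}).\]
As $\Sigma$ is skew-symmetric and $\nabla p$ is symmetric,
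\begin{equation}\label{eq:skew}
p\cdot\Sigma p=0,\qquad p\cdot(\nabla\cdot\Sigma)=-\nabla\cdot(\Sigma p),\qquad\nabla\cdot q=\nabla\cdot\bar\Aa p.
\end{equation}

\step1{Proof of (i).}
Expanding $\nabla\tau\cdot a\nabla\tau=p\cdot q+\nabla\theta\cdot q+\varrho\cdot\nabla\tau$ and using~\eqref{eq:skew}, we get
\[\nabla\tau\cdot a\nabla\tau=1-\varphi^{-2}+\nabla\cdot(\theta q-\Sigma p)+\big(\varrho\cdot\nabla\tau-\theta\,\nabla\cdot\bar\Aa p\big).\]
We take the two brackets as $Q$ and $E$. The bounds follow from $|q|=|a\nabla\tau-\varrho|\lesssim\Mc$.

\step2{Proof of (ii).}
Let $U:=\partial_t^2\bar u$ and $Z:=(a\theta-\Sigma)p$. By~\eqref{eq:flux},
\[(\partial_t^2-\nabla\cdot a\nabla)w=-\phi_i\partial_iU+\nabla\cdot\mathcal R\bar u.\]
Substituting $\nabla=\bar\Dc-p\,\partial_t$ gives $-\phi_i\partial_iU=\theta\dot U-\phi_i\bar\Dc_iU$ and
\begin{equation}\label{eq:Ru}
\mathcal R\bar u-ZU=(a\phi_i-\sigma_i)\big(\bar\Dc\partial_i\bar u-p\,\bar\Dc_i\partial_t\bar u\big)+g_i\partial_i\bar u.
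\end{equation}
The leading part of the source is thus
\[\theta\dot U+\nabla\cdot(ZU)=\Dc\cdot(ZU)+(\theta-\nabla\tau\cdot Z)\dot U.\]
By~\eqref{eq:skew} and the symmetry of $a$, the last coefficient equals
\[\theta-\theta\,p\cdot(q+\varrho)+\nabla\theta\cdot\Sigma p=\theta(\varphi^{-2}-p\cdot\varrho)+\nabla\cdot(\theta\Sigma p).\]
This proves the equation for $w$, with
\begin{gather*}
Y:=ZU,\qquad F_1:=\mathcal R\bar u-ZU+\theta\Sigma p\,\dot U,\\
F_0:=-\phi_i\bar\Dc_iU+\theta(\varphi^{-2}-p\cdot\varrho)\dot U-\theta\Sigma p\cdot\nabla\dot U.
\end{gather*}
The bounds follow from~\eqref{eq:Ru} and Lemma~\ref{lem:free}, since $\varphi^{-1}\lesssim\langle t-\varphi\rangle/\langle t\rangle$ and $\delta^2\le\delta T^{-1/2}$.\qed

\subsection{Proof of Theorem~\ref{th:main}(i)}
Define the weights $m:=2-\arctan(t-\tau)$ and $\omega:=\langle t-\tau\rangle^{-2}$. They satisfy
\[c\le m\le C,\qquad\dot m=-\omega,\qquad|\dot\omega|\le\omega,\qquad\Dc m=\Dc\omega=0.\]
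We shall estimate
\[A:=\sup_{t\le T}\|Dw\|,\qquad N:=\Big(\int_0^T\!\!\int\omega|\Dc w|^2\Big)^{1/2}.\]
The energy estimate for time derivatives of $u$, Lemma~\ref{lem:free} and~\eqref{eq:cacc} give the rough bound $\|D\partial_t^jw\|\lesssim1$ for $j\le2$. By~\eqref{eq:cacc} again,
\begin{equation}\label{eq:rough}
\|\Mc\dot w\|\lesssim A+\delta\lesssim1,\qquad\|\Mc\ddot w\|\lesssim1.
\end{equation}
Since $w$ is smooth in time with values in $H^1$, \eqref{eq:cacc} also shows that $N<\infty$ and justifies the integrations by parts below. We fix $t_1\le T$, write $\iint$ for the integral over $(0,t_1)\times\R^d$, and write $\int_{t_1}$ for the spatial integral at time $t_1$.

\step1{Weighted energy identity.}
Test the equation for $w$ with $m\dot w$. As $\nabla m=\omega\nabla\tau$, the left-hand side becomes
\[\frac12\frac d{dt}\int m(\dot w^2+\nabla w\cdot a\nabla w)+\frac12\int\omega\Big(\Dc w\cdot a\Dc w+(1-\nabla\tau\cdot a\nabla\tau)\dot w^2\Big).\]
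Proposition~\ref{prop:null} then yields
\begin{equation}\label{eq:ghost}
c\int_{t_1}|Dw|^2+c\iint\omega|\Dc w|^2\le\frac12\iint\omega\dot w^2(\nabla\cdot Q+E)+\iint m\dot w\,(\Dc\cdot Y+F_0+\nabla\cdot F_1).
\end{equation}

\step2{The eikonal terms.}
We have $\nabla(\omega\dot w^2)=2\omega\dot w\,\Dc\dot w-\nabla\tau\,\partial_t(\omega\dot w^2)$. Since $Q$ and $\tau$ do not depend on time, integrating by parts in space and then in time gives
\[\iint\omega\dot w^2\,\nabla\cdot Q=2\iint\partial_t(\omega\dot w)\,Q\cdot\Dc w+\int_{t_1}\omega\dot w\,Q\cdot(\dot w\nabla\tau-2\Dc w).\]
By~\eqref{eq:rough}, this is at most $C\delta\sqrt T\,N+C\delta(A+\delta)$. Moreover $\omega|E|\lesssim\delta\gamma(t)\Mc$, so $\iint\omega\dot w^2|E|\lesssim\eta A$.

\step3{The source terms.}
The same integrations by parts give
\begin{align*}
\iint m\dot w\,\Dc\cdot Y&=\iint\partial_t(mY)\cdot\Dc w-\int_{t_1}mY\cdot\nabla w,\\
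\iint m\dot w\,\nabla\cdot F_1&=\iint\big(\partial_t(mF_1)\cdot\nabla w-\omega\dot w\,F_1\cdot\nabla\tau\big)-\int_{t_1}mF_1\cdot\nabla w.
\end{align*}
By Proposition~\ref{prop:null}(ii) and~\eqref{eq:rough}, the first line is at most $C\eta N+C\delta A$, and the second is at most $C\eta(A+\delta)$. The term with $F_0$ is at most $C\eta A$.

\step4{Conclusion.}
Taking the supremum over $t_1$ in~\eqref{eq:ghost}, we obtain $A^2+N^2\lesssim\eta(A+N+\delta)$, hence $A\lesssim\eta$. Since $\mathcal E_\e(T)\lesssim A+\delta$, this proves~\eqref{eq:main}.\qed

\subsection{Proof of Theorem~\ref{th:main}(ii)}
The medium is a grating whose grooves are radial and have width comparable to the Fresnel scale. Constants may now depend on $f$. Write $T$ for $t$, and set $\eta:=\min\{1,\e\sqrt T\mu_*(\sqrt T/\e)\}$ and $n:=\kappa\sqrt T$. We first choose $\kappa$ small, and then $t_0$ large.

\step1{Construction.}
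Fix a nonzero $\chi\in C_c^\infty(\frac14,\frac12)$ with $\chi\ge0$, and define
\[H:=\eta\,\chi(|x|/T)\cos(n\hat x_1),\qquad b:=(\triangle H)\Id-\nabla^2H,\qquad\Aa(\tfrac\cdot\e):=\Id+b.\]
Then $|\nabla^jH|\lesssim_j\eta\kappa^jT^{-j/2}$, so $|b|\lesssim\eta\kappa^2/T$. As rescaled correctors, we may take $\phi=0$ and $(\sigma_i)_{jl}=\delta_{ij}\partial_lH-\delta_{il}\partial_jH$. Their oscillation on the scale $r$ is at most $C\kappa\eta T^{-1/2}\min\{1,r/\sqrt T\}$. By concavity of $\mu_*$, this is at most $\e\mu_*(r/\e)$ for small $\kappa$, as required.

\step2{The wave is delayed.}
Let $\psi(x):=-\frac12\int_0^{|x|}\hat x\cdot b(r\hat x)\hat x\,dr$. In polar coordinates, $\hat x\cdot b\hat x=\frac{d-1}r\partial_rH+r^{-2}\triangle_{\mathbb S^{d-1}}H$. Hence $\psi$ vanishes on $B_{T/4}$, we have $|\nabla^j\psi|\lesssim\eta\kappa^{2+j}T^{-j/2}$ for $j\le2$, and for some $c_\chi>0$,
\begin{equation}\label{eq:delay}
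\psi=c_\chi\,\eta\kappa^2\big((1-\hat x_1^2)\cos(n\hat x_1)+O(1/n)\big)\qquad\text{for $|x|\ge T/2$}.
\end{equation}
As $b$ is divergence-free, $\tilde u:=\bar u-\psi\partial_t\bar u$ satisfies
\[(\partial_t^2+L_\e)\tilde u-f=\big(2\nabla\psi\cdot\nabla\partial_t\bar u-b:\nabla^2\bar u\big)+\triangle\psi\,\partial_t\bar u+b:\nabla^2(\psi\partial_t\bar u).\]
By the choice of $\psi$, the bracket vanishes if each gradient acting on $\bar u$ is replaced by $-\hat x\partial_t$. By Lemma~\ref{lem:free}, its norm is thus $O(\eta\kappa^2T^{-1/2}\langle t\rangle^{-1})$. The other two terms have norm $O(\eta\kappa^4/T)$. The energy estimate gives
\[\|\partial_t(u_\e-\tilde u)(T)\|\lesssim\eta\kappa^2\big(\kappa^2+T^{-1/2}\log T\big).\]
For $t>1$, $\partial_t\bar u$ is a nonzero free wave, so $\|\partial_t^2\bar u(T)\|$ has a positive limit as $T\uparrow\infty$ by equipartition of energy. The function $\partial_t^2\bar u(T)$ is radial, and its norm on $B_{T/2}$ is $O(1/T)$ by Lemma~\ref{lem:free}. Since $d\ge2$, \eqref{eq:delay} yields, for large $n$,
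\[\|\partial_t(\tilde u-\bar u)(T)\|=\|\psi\,\partial_t^2\bar u(T)\|\ge c\,\eta\kappa^2.\]
The claim follows from the triangle inequality.\qed

\section{Spectral approach and complex frequencies}\label{sec:spec}
This section contains the proof of Theorem~\ref{th:bloch}. We show that, for most $\nu$, the function $\Phi_\nu$ is close to a quasimode with defect $O(\eta/T)$. Integrals are over $B_R$, and we set
\[X:=H_0^1(B_R;\C),\qquad\|v\|_X^2:=\int|\nabla v|^2+\frac1T\int|v|^2.\]

\step1{Factorization.}
Let $\nu\in[1,3]$, and write $\Phi,\Lambda$ for $\Phi_\nu,\Lambda_\nu$. Since $\Phi$, $1/\Phi$ and $L\Phi$ are bounded, Caccioppoli's inequality shows that multiplication by $\Phi$ is an automorphism of $X$. Let $J:=\Im(\bar\Phi a\nabla\Phi)$ and $W:=\Re(\bar\Phi(L-\Lambda)\Phi)$. We have
\[\bar\Phi a\nabla\Phi=\tfrac12a\nabla|\Phi|^2+iJ,\qquad W=\nabla\bar\Phi\cdot a\nabla\Phi-\Lambda|\Phi|^2+\tfrac12L|\Phi|^2.\]
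For $v\in\C+X$ and $y\in X$, Leibniz' rule then gives
\[\big\langle(L-\Lambda)(\Phi v),\Phi y\big\rangle=\int|\Phi|^2\,\nabla\bar y\cdot a\nabla v-iJ\cdot(\bar y\nabla v-v\nabla\bar y)+Wv\bar y.\]
We insert the assumed decompositions of $J$ and $W$. By skew-symmetry, $\nabla\cdot\Sigma$ contributes $-2i\int\nabla\bar y\cdot\Sigma\nabla v$. Next, we replace $(v,y)$ by $e^{i\vartheta}(v,y)$, where $\vartheta:=-\chi/(2\nu)$. This produces a term $2\nu e\cdot\nabla\vartheta\,v\bar y$, which cancels $e\cdot\nabla\chi\,v\bar y$. With $\tilde\Phi:=e^{i\vartheta}\Phi$, we get
\begin{equation}\label{eq:form}
\big\langle(L-\Lambda)(\tilde\Phi v),\tilde\Phi y\big\rangle=b_\nu(v,y):=\int\nabla\bar y\cdot a\nabla v-i\nu\int e\cdot(\bar y\nabla v-v\nabla\bar y)+r_\nu(v,y),
\end{equation}
where
\begin{multline*}
r_\nu(v,y):=\int\Big[(\nabla\bar y-i\bar y\nabla\vartheta)\cdot\big((1+n)a-2i\Sigma\big)(\nabla v+iv\nabla\vartheta)-\nabla\bar y\cdot a\nabla v\\
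-ig\cdot(\bar y\nabla v-v\nabla\bar y)-Q\cdot\nabla(v\bar y)+(E+2g\cdot\nabla\vartheta)v\bar y\Big].
\end{multline*}
These formulas define $r_\nu$ and $b_\nu$ for all $\nu\in\mathbb D$. The forms are holomorphic in $\nu$, and they are Hermitian for real $\nu$. By~\eqref{eq:hyp}, for $v,y\in X$,
\begin{equation}\label{eq:rbound}
|r_\nu(v,y)|\lesssim c_0\|v\|_X\|y\|_X,\qquad|b_\nu(1,y)|=|r_\nu(1,y)|\lesssim\eta\,(|B_R|/T)^{1/2}\|y\|_X.
\end{equation}

\step2{Coercivity in the upper half-plane.}
Define
\[\mathcal B_\nu(v,y):=\frac1\nu b_\nu(v,y)-\frac iT\int v\bar y,\qquad\ell_\nu(y):=\frac1\nu b_\nu(1,y).\]
Let $|\nu-2|\le1$ and $s:=\Im\nu\ge0$. After division by $\nu$, the transport term in~\eqref{eq:form} is real for $y=v$. The function $\nu\mapsto\nu^{-1}r_\nu(v,v)$ is holomorphic on $\mathbb D$ and real on the real axis. By~\eqref{eq:rbound} and Cauchy's estimate, its imaginary part is $O(c_0s\|v\|_X^2)$. Since $-\Im\nu^{-1}\ge s/9$, we obtain for small $c_0$
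\begin{equation}\label{eq:coer}
-\Im\mathcal B_\nu(v,v)\ge c\,s\int|\nabla v|^2+\frac1{2T}\int|v|^2\ge c\,s\|v\|_X^2.
\end{equation}
We also have $\Re(\nu\mathcal B_\nu(v,v))\ge\frac\lambda2\int|\nabla v|^2-C\int|v|^2$. Together with~\eqref{eq:coer}, this gives $|\mathcal B_\nu(v,v)|\ge c_T\|v\|_X^2$, including for $s=0$. By the Lax--Milgram theorem, there is a unique $v_\nu\in X$ with $\mathcal B_\nu(v_\nu,\cdot)=\ell_\nu$, and $v_\nu$ is holomorphic in a neighborhood of the closed half-disk.

\step3{Contour deformation.}
The function $H(\nu):=\overline{\ell_{\bar\nu}(v_\nu)}$ is holomorphic near the closed half-disk. By~\eqref{eq:rbound} and~\eqref{eq:coer}, it satisfies $|H(\nu)|\lesssim\eta^2|B_R|/(sT)$. For real $\nu$,
\[\Im H(\nu)=-\Im\mathcal B_\nu(v_\nu,v_\nu)=\frac1T\int|v_\nu|^2.\]
We integrate $(1-(\nu-2)^2)H(\nu)$ over $[1,3]$ and move the contour to the upper semicircle, on which $|1-(\nu-2)^2|=2s$. Taking the imaginary part, we get
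\begin{equation}\label{eq:sumrule}
\int_1^3\big(1-(\nu-2)^2\big)N_\nu^2\,d\nu\lesssim\eta^2,\qquad N_\nu^2:=\fint_{B_R}|v_\nu|^2.
\end{equation}

\step4{Conclusion.}
For real $\nu$, let $\Psi:=\tilde\Phi(1-v_\nu)$. Since $b_\nu(1-v_\nu,y)=-\frac{i\nu}T\int v_\nu\bar y$, we deduce from~\eqref{eq:form} that
\[|(L-\Lambda)\Psi|\lesssim|v_\nu|/T,\qquad|\Psi-\Phi|\lesssim\eta+|v_\nu|\qquad\text{in $B_R$}.\]
Caccioppoli's inequality gives $\fint_{B_{R/2}}|\nabla\Psi|^2\lesssim1+N_\nu^2$. Therefore
\[\|(L-\Lambda)(\zeta_R\Psi)\|_{H^{-1}(\R^d)}\lesssim\frac{N_\nu}T+\frac{1+N_\nu}R.\]
For all $z\ge0$ we have $|e^{-it\sqrt z}-e^{-it\sqrt\Lambda}|\lesssim|t||z-\Lambda|(1+z)^{-1/2}$. By the spectral theorem, and since $R\ge T$,
\[\sup_{|t|\le T}\big\|(e^{-it\sqrt L}-e^{-it\sqrt\Lambda})(\zeta_R\Phi)\big\|\lesssim\eta+N_\nu+T/R.\]
Squaring and using~\eqref{eq:sumrule} proves the theorem.\qed

\section{Approximate Bloch waves in the random setting}\label{sec:random}
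This section contains the proof of Theorem~\ref{th:gauss}. We write $a=\Aa(\frac\cdot\e)$ and $L=L_\e$, and constants may depend on $\alpha$ and on the law of $\Aa$. For part~(i), we replace $\beta$ by a number slightly smaller than $\beta\wedge d$. We may thus assume that
\[\beta<d,\qquad\beta\notin\mathbb N,\qquad\alpha<\frac\beta{2-\beta\wedge1}.\]
We write $Y\prec\delta$ if $\|Y\|_{L^q(\Omega)}\le C_{q,\kappa}\e^{-\kappa}\delta$ for all $q<\infty$ and $\kappa>0$, uniformly in the other parameters.

We use two known properties of Gaussian coefficient fields.
\begin{itemize}
\item[(P)] If the random variable $Y=Y(a)$ has functional derivative $\partial_xY=\partial Y/\partial a(x)$, then for $2\le q<\infty$,
\[\|Y-\E Y\|_{L^q(\Omega)}^2\le C_q\Big\|\iint|\partial_xY||\partial_{x'}Y|\,\big\langle\tfrac{x-x'}\e\big\rangle^{-\beta}dx\,dx'\Big\|_{L^{q/2}(\Omega)}.\]
This is the multiscale Poincar\'e inequality of~\cite[Theorem~3.1]{DG2}, in the moment form of~\cite{DG1}, after integration over scales.
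\item[(R)] There is a stationary field $\mathcal C\prec1$ such that, if $Lu=0$ in $B_{r'}(x)$ and $\e\le r\le r'$,
\[\fint_{B_r(x)}|\nabla u|^2\le\mathcal C(x)^2\fint_{B_{r'}(x)}|\nabla u|^2.\]
This is~\cite[Lemma~1(a)]{GNO}, where $\mathcal C^2$ is a multiple of the $d$th power of the minimal radius.
\end{itemize}

\subsection{Definition of penalized Bloch waves}
Instead of expanding in powers of $\e$, we make the Bloch eigenvalue problem coercive by penalizing local averages. Let $K:=16/\lambda$, and consider $(k,z)\in\C^d\times\C$ with $|k|<2K$ and $|z-k\cdot\bar\Aa k|<2$. Set
\[\Ac_{k,z}y:=-(\nabla+ik)\cdot a(\nabla+ik)y-zy+M\rho*\rho*y,\]
where $\rho$ is a smooth radial probability density. The real part of the quadratic form of $\Ac_{k,z}$ is bounded below by the form with Fourier symbol $\frac\lambda2|\xi|^2-C+M\hat\rho(\xi)^2$. We fix $M$ large, and then $\rho$ with small support in $B_{1/2}$, so that this symbol is at least $c\langle\xi\rangle^2$.

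Coercivity is preserved under conjugation by slowly varying exponential weights. Hence, if $F=(F_0,F_1)$ is uniformly locally in $L^2$, the equation $\Ac_{k,z}y=F_0+\nabla\cdot F_1$ has a unique solution that is uniformly locally in $H^1$. For some $c_1>0$ and all $x$, it satisfies
\begin{equation}\label{eq:weight}
\big\|e^{-2c_1|\cdot-x|}(|y|+|\nabla y|)\big\|\lesssim\big\|e^{-2c_1|\cdot-x|}F\big\|.
\end{equation}

Let $\psi_{k,z}$ solve $\Ac_{k,z}\psi_{k,z}=M$. It is stationary, and it is holomorphic in $(k,z)$. The estimates of De Giorgi--Nash--Moser and Caccioppoli, applied locally to $e^{ik\cdot x}\psi_{k,z}$, give some $\gamma>0$ and the deterministic bounds
\begin{equation}\label{eq:DG}
\|\psi_{k,z}\|_{C^\gamma(\R^d)}\lesssim1,\qquad\fint_{B_r(x)}|\nabla\psi_{k,z}|^2\lesssim r^{2\gamma-2}\quad\text{for $r\le1$}.
\end{equation}
The transpose of $\Ac_{k,z}$ is $\Ac_{-k,z}$. Testing the equations for $\psi_{k,z}$ and $\psi_{-k,z}$ against each other thus gives $\E\psi_{k,z}=\E\psi_{-k,z}$. We also have $\overline{\psi_{k,z}}=\psi_{-\bar k,\bar z}$.

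By qualitative homogenization and~\eqref{eq:DG}, almost surely as $\e\downarrow0$, $\psi_{k,z}$ converges locally uniformly to the constant $\psi_0:=M/(M+k\cdot\bar\Aa k-z)$, and $a(\nabla+ik)\psi_{k,z}\rightharpoonup i\psi_0\bar\Aa k$. By the theorems of Vitali and Rouch\'e, for small $\e$ and $|k|\le K$, the equation $\E\psi_{k,z}=1$ has a unique solution $z=\Lambda_\e(k)$ with $|z-k\cdot\bar\Aa k|<1$. The function $\Lambda_\e$ is holomorphic, even, and real for real $k$, and it converges uniformly to $k\cdot\bar\Aa k$.

We set $\psi_k:=\psi_{k,\Lambda_\e(k)}$, so that $\E\psi_k=1$ and
\begin{equation}\label{eq:defect}
(L-\Lambda_\e(k))(e^{ik\cdot x}\psi_k)=e^{ik\cdot x}V_k,\qquad V_k:=-M\rho*\rho*(\psi_k-1).
\end{equation}
For $\Phi=e^{ik\cdot x}\psi_k$ with $k$ real, the three quantities in Theorem~\ref{th:bloch} are $\psi_k\psi_{-k}$ and
\[J_k:=\tfrac1{2i}\big(\psi_{-k}\,a(\nabla+ik)\psi_k-\psi_k\,a(\nabla-ik)\psi_{-k}\big),\qquad W_k:=\tfrac12(\psi_{-k}V_k+\psi_kV_{-k}).\]
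These expressions are stationary and holomorphic in $k$. By~\eqref{eq:defect} and the convergences above,
\begin{equation}\label{eq:J}
\nabla\cdot J_k=\tfrac1{2i}(\psi_kV_{-k}-\psi_{-k}V_k),\qquad\sup_{|k|\le K}|\E J_k-\bar\Aa k|\to0.
\end{equation}

The only quantitative input that we need from probability is the following.

\begin{prop}\label{prop:fluct}
Let $\theta$ be deterministic, bounded and compactly supported, and let $\theta^*(x):=\sup_{x'}e^{-c_1|x-x'|}|\theta(x')|$. For $|k|\le K$ and $\Xi\in\{\psi_k,J_k,W_k\}$,
\[\int\theta\,(\Xi-\E\Xi)\ \prec\ \e^{\beta/2}\Big(\iint\frac{\theta^*(x)\theta^*(x')}{|x-x'|^\beta}\,dx\,dx'\Big)^{1/2}.\]
\end{prop}

It also implies that $\Lambda_\e$ is a polynomial to the relevant accuracy.

\begin{lem}\label{lem:poly}
There is a real even polynomial $P(\xi)=\xi\cdot\bar\Aa\xi+O(|\xi|^4)$ of degree less than $2+\beta$ such that $\Lambda_\e(k)-\e^{-2}P(\e k)\prec\e^\beta$ for $|k|\le K/2$.
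\end{lem}

\subsection{Proof of Proposition~\ref{prop:fluct}}
We follow the sensitivity calculus of~\cite{GNO}. Write $\Ac_k:=\Ac_{k,\Lambda_\e(k)}$ and $[F]_r(x):=(\fint_{B_r(x)}|F|^2)^{1/2}$.

\step1{Regularity down to the scale $\e$.}
Let $m$ be a deterministic bounded weight with $m(x')\le e^{c_1|x-x'|}m(x)$. We claim that
\begin{equation}\label{eq:reg}
\Ac_ky=F_0+\nabla\cdot F_1,\quad[F]_\e\prec m\qquad\Longrightarrow\qquad[y]_\e+[\nabla y]_\e\prec m.
\end{equation}
It suffices to argue at $x=0$, with $m(0)=1$. By~\eqref{eq:weight} and Minkowski's inequality, $\|y\|_{H^1(B_2)}\prec1$. Hence $u:=e^{ik\cdot x}y$ solves $Lu=\Lambda_\e u+\tilde F_0+\nabla\cdot\tilde F_1$ in $B$, with $[\tilde F]_r\prec1$ for $\e\le r\le1$.

For dyadic $s\le1$, let $u_s$ solve $Lu_s=0$ in $B_s$ with $u_s=u$ on $\partial B_s$. The energy estimate gives $[\nabla(u-u_s)]_s\lesssim[\tilde F]_s+s[u]_s$. For dyadic $r\ge\e$, we write $u=u_1+\sum_{r<s\le1}(u_{s/2}-u_s)+(u-u_r)$ on $B_r$, and we apply (R) to $u_1$ and to each $u_{s/2}-u_s$. This gives the first of the two inequalities
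\[[\nabla u]_r\lesssim\mathcal C\Big([\nabla u]_1+\sum_{r\le s\le1}\big([\tilde F]_s+s[u]_s\big)\Big),\qquad[u]_r\lesssim[u]_1+\sum_{r\le s\le1}s[\nabla u]_s,\]
and the second follows from Poincar\'e's inequality. The sums have $O(|\log\e|)$ terms. Hence, if $[\nabla u]_r\prec r^{-p}$ for all $r\in[\e,1]$, then the same holds with $p$ replaced by $(p-1)\vee0$. Starting from $p=d/2$, we reach~\eqref{eq:reg} in finitely many steps.

Taking $m=1$ shows that $\Mc:=1+|\nabla\psi_k|+|\nabla\psi_{-k}|$ satisfies $[\Mc]_\e\prec1$.

\step2{Functional derivative.}
The number $\Lambda_\e(k)$ is deterministic and stays fixed when $a$ varies. A variation $\delta a$ thus induces
\[\Ac_{\pm k}\,\delta\psi_{\pm k}=(\nabla\pm ik)\cdot\delta a\,(\nabla\pm ik)\psi_{\pm k}.\]
Let $Y$ be a component of $\int\theta\,\Xi$. By the definition of $\Xi$ and~\eqref{eq:DG},
\[\delta Y=\int F_2:\delta a+\sum_\pm\int\big(F_0^\pm\,\delta\psi_{\pm k}-F_1^\pm\cdot\nabla\delta\psi_{\pm k}\big),\qquad|F_0^\pm|+|F_1^\pm|+|F_2|\lesssim\theta^*\Mc.\]
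Let $y^\pm$ solve $\Ac_{\mp k}y^\pm=F_0^\pm+\nabla\cdot F_1^\pm$. By transposition, the sum over $\pm$ equals
\[-\sum_\pm\int(\nabla\mp ik)y^\pm\cdot\delta a\,(\nabla\pm ik)\psi_{\pm k}.\]
By~\eqref{eq:reg} with $m=\theta^*$ and the Cauchy--Schwarz inequality, we get $\fint_{B_\e(x)}|\partial Y|\prec\theta^*(x)$. The kernel in~(P) varies by a bounded factor on balls of radius $\e$, and it is at most $\e^\beta|x-x'|^{-\beta}$. We conclude by~(P) and Minkowski's inequality.\qed

\subsection{Proof of Lemma~\ref{lem:poly}}

\step1{Comparison of two scales.}
Let $\rho_r:=r^{-d}\rho(\frac\cdot r)$ for $r\le1$. Comparing $\psi_k$ with $\rho_r*\psi_k$, we deduce from~\eqref{eq:DG} and Proposition~\ref{prop:fluct} that $\psi_k-1\prec r^\gamma+r^{-d}\e^{\beta/2}$. Hence $\psi_k-1\prec\e^c$.

Let $\e'\in[\frac\e2,\e]$ and $|k|\le K/2$. Carry out the construction with $\e'$ and the wave vector $k'=k\e/\e'$, and evaluate it at the point $x\e'/\e$. This gives a second solution $(\Lambda',\psi'_{\pm k},V'_{\pm k})$ of~\eqref{eq:defect} for the same operator $L$, with rescaled $M$ and $\rho$, and with $\Lambda'=(\e'/\e)^2\Lambda_{\e'}(k')$. Testing the two equations against each other gives
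\[(\Lambda'-\Lambda_\e(k))\,\E[\psi'_{-k}\psi_k]=\E[\psi'_{-k}V_k]-\E[\psi_kV'_{-k}].\]
By stationarity, $\E V_k=0$, and Proposition~\ref{prop:fluct},
\begin{equation}\label{eq:mean}
\E[\psi'_{-k}V_k]=-M\,\E\big[(\rho*(\psi'_{-k}-1))\,(\rho*(\psi_k-1))\big]\prec\e^\beta.
\end{equation}
The other term is estimated in the same way, and $\E[\psi'_{-k}\psi_k]\to1$. Therefore $p_\e(\xi):=\e^2\Lambda_\e(\xi/\e)$ satisfies, for any $\lfloor\beta\rfloor<\beta'<\beta$,
\begin{equation}\label{eq:pe}
|p_\e-p_{\e'}|\lesssim_{\beta'}\e^{2+\beta'}\qquad\text{on the complex ball $|\xi|\le K\e/2$}.
\end{equation}

\step2{Conclusion.}
Let $\mathcal T$ denote the Taylor polynomial at $0$ of degree $N:=2+\lfloor\beta\rfloor$, and note that $N<2+\beta'<N+1$. By~\eqref{eq:pe} and Cauchy's estimates, the coefficients of degree $j\le N$ of $\mathcal Tp_\e$ converge with error $O(\e^{2+\beta'-j})$. Let $P:=\lim\mathcal Tp_\e$, which depends on our choice of $\beta$ only through $\lfloor\beta\rfloor$.

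Next, write $p_\e=p_{2^l\e}+\sum_{j=1}^l(p_{2^{j-1}\e}-p_{2^j\e})$, with $2^l\e$ comparable to a small constant. Using~\eqref{eq:pe} and Cauchy's estimates again, we get for $|\xi|\le K\e/2$,
\[|p_\e-\mathcal Tp_\e|\lesssim\e^{N+1}+\sum_{j\ge1}2^{-j(N+1)}(2^j\e)^{2+\beta'}\lesssim\e^{2+\beta'}.\]
This proves the estimate. The other properties of $P$ follow from those of $\Lambda_\e$.\qed

\subsection{Proof of Theorem~\ref{th:gauss}(i)}
Set
\[T:=\e^{-\alpha},\qquad R:=T^2,\qquad\eta_*:=\e^{\beta/2}T^{1-\frac{\beta\wedge1}2}.\]
By our assumption on $\alpha$, $\eta_*$ is a positive power of $\e$, and $\sqrt T\e^{\beta/2}\le\eta_*$. Let $|\cdot|_\infty$ denote the supremum over $x\in B_{2R}$ and complex $|k|\le K/2$. If $Y_k(x)$ is stationary and holomorphic in $|k|<K$, then
\[|Y_k|+|\nabla Y_k|\prec\delta\qquad\Longrightarrow\qquad|Y|_\infty\prec\delta.\]
Indeed, this follows from the mean-value inequality in $k$ and the embedding $W^{1,q}\subset L^\infty$ on unit balls with $q$ large, since $R$ is a power of $\e^{-1}$. We use it for all the convolutions with smooth kernels below.

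\step1{Density and current.}
As in the previous proof, $|\psi-1|_\infty\prec\e^c$. Proposition~\ref{prop:fluct} also gives $|V|_\infty\prec\e^{\beta/2}$, hence $|W|_\infty+|\nabla\cdot J|_\infty\prec\e^{\beta/2}$ by~\eqref{eq:J}.

The integrable kernel $\mathcal K:=\int_0^1x\rho_r\frac{dr}r$ satisfies $\nabla\cdot\mathcal K=\delta_0-\rho$. With $\tilde J:=J_k-\E J_k$, it follows that
\[\tilde J=\nabla\cdot\Sigma+g,\qquad\Sigma_{jl}:=\mathcal K_l*\tilde J_j-\mathcal K_j*\tilde J_l,\qquad g:=\rho*\tilde J+\mathcal K*(\nabla\cdot J_k).\]
The supremum of $|g|$ over $x\in B_R$ and $|k|\le K/2$ is $\prec\e^{\beta/2}$. Moreover, $|(x\rho_r)*\tilde J|_\infty$ is $O(r^\gamma)$ by~\eqref{eq:DG}, and it is $\prec r^{-d}\e^{\beta/2}$ by Proposition~\ref{prop:fluct}. Splitting the integral over $r$ at a small power of $\e$ gives $|\Sigma|_\infty\prec\e^c$.

\step2{Averages of the eigendefect over Fresnel zones.}
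Fix a unit vector $e$, and write $x=(x\cdot e)e+x_\perp$. For $r\ge1$, consider the kernel
\[\rho^e_r(x):=r^{-d-1}\rho\big(r^{-2}(x\cdot e)e+r^{-1}x_\perp\big),\qquad-r\partial_r\rho_r^e=\nabla\cdot\big((2(x\cdot e)e+x_\perp)\rho_r^e\big),\]
which is supported in a tube of length $r^2$ and width $r$. We obtain $W_k=e\cdot\nabla\chi+\nabla\cdot Q+E$, where
\[\chi:=2\int_1^{\sqrt T}((x\cdot e)\rho^e_r)*W_k\,\frac{dr}r,\qquad Q:=\mathcal K*W_k+\int_1^{\sqrt T}(x_\perp\rho_r^e)*W_k\,\frac{dr}r,\qquad E:=\rho^e_{\sqrt T}*W_k.\]

The average of $|x|^{-\beta}$ over any translate of this tube is $O(r^{-2(\beta\wedge1)})$. For $\beta<1$, this follows from $|x|\ge|x\cdot e|$. For $1<\beta<d$, integrating first in the direction $e$ gives the bound $Cr^{-2}\fint_{|x_\perp|\le r}|x_\perp|^{1-\beta}\lesssim r^{-2}$.

Now let $\theta$ be supported in the tube, with $|\theta|\lesssim r^{-d-1}$. Then $\theta^*$ is bounded by an exponentially weighted sum of normalized indicator functions of translates of the tube. Proposition~\ref{prop:fluct} yields
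\[\theta*(W_k-\E W_k)\prec\e^{\beta/2}r^{-(\beta\wedge1)}.\]
The kernel $(x\cdot e)\rho_r^e$ is $r^2$ times such a $\theta$. Its gradient and the kernel $x_\perp\rho_r^e$ are $r$ times such a $\theta$. All three have integral zero. Finally, $\E W_k\prec\e^\beta$ by~\eqref{eq:mean} with $\e'=\e$. Altogether, with suprema over $x\in B_R$ and $|k|\le K/2$,
\[\sup\Big(|\chi|+\sqrt T\,(|\nabla\chi|+|g|+|Q|)+T|E|\Big)\prec\eta_*.\]

\step3{Application of Theorem~\ref{th:bloch}.}
By~\eqref{eq:J} and the inverse function theorem, for small $\e$ there is a holomorphic map $k_\e$ from $\{|p|<4\}$ to $\{|k|\le K/2\}$ with $\E J_{k_\e(p)}=p$. It is real for real $p$, and it converges to $\bar\Aa^{-1}p$ in $C^1_{\rm loc}$.

Take $k=k_\e(\nu e)$, $\Phi_\nu=e^{ik\cdot x}\psi_k$, and $\Lambda_\nu=\Lambda_\e(k)$. By Steps~1--2 and Markov's inequality, for each $e$, there is an event of probability at least $1-\e$ on which $|\psi-1|_\infty\le\e^c$ and the assumptions of Theorem~\ref{th:bloch} hold with $\eta=\e^c$.

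We take the expectation of the resulting estimate, using unitarity on the exceptional event, and we integrate over $e$. The image under $k_\e$ of the real shell $\{\frac54\le|p|\le\frac{11}4\}$ contains a fixed neighborhood $S'$ of $S:=\{\frac43\le|\bar\Aa\xi|\le\frac83\}$. By Lemma~\ref{lem:poly} and $\alpha<\beta$, the function $\omega(k):=\e^{-1}|P(\e k)|^{1/2}$ satisfies $T|\omega-\sqrt{\Lambda_\e}|\lesssim\e^c$ on $S'$. Hence, for $|t|\le T$,
\begin{equation}\label{eq:trains}
\int_{S'}\E\big\|(e^{-it\sqrt L}-e^{-it\omega(k)})(\zeta_Re^{ik\cdot x})\big\|^2dk\lesssim\e^c.
\end{equation}

\step4{Conclusion.}
By stationarity, $\E[e^{-it\sqrt L}]$ is a Fourier multiplier, whose symbol satisfies $|C_t|\le1$. By unitarity,
\[\E\big\|e^{-it\sqrt L}u^\circ-e^{-it\sqrt{\bar L_\e}}u^\circ\big\|^2=\int m^\e_t\,|\widehat{u^\circ}|^2\frac{d\xi}{(2\pi)^d},\qquad m_t^\e(\xi):=2-2\Re\big(e^{it\omega(\xi)}C_t(\xi)\big)\in[0,4].\]
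In the same way, the left-hand side of~\eqref{eq:trains} equals
\[\int_{S'}\int\Big(2-2\Re\big(e^{it\omega(k)}C_t(\xi)\big)\Big)\,|\hat\zeta_R(\xi-k)|^2\frac{d\xi}{(2\pi)^d}\,dk.\]
The integrand is nonnegative, so we may restrict to $\xi\in S$. Since $\omega$ is uniformly Lipschitz on $S'$, replacing $\omega(k)$ by $\omega(\xi)$ costs $O(T/R)$. Integrating in $k$, we obtain $\int_Sm_t^\e\lesssim\e^c$ for $|t|\le\e^{-\alpha}$.

By scaling, $m_t^\e(2^j\xi)=m_{2^jt}^{2^j\e}(\xi)$. As $\alpha<\alpha_*$ is arbitrary, the same bound holds on each shell $2^jS$, and these shells cover $\R^d\setminus\{0\}$. This proves the algebraic rate, and the general case follows by density.\qed

\subsection{Proof of Theorem~\ref{th:gauss}(ii)}
Let $T:=\e^{-\beta/(2-\beta)}$ and $u:=e^{-it\sqrt L}u^\circ$. Assume for contradiction that $\sup_{0\le t\le T}\E\|u-\E u\|^2\to0$ along a subsequence.

\step1{Shift of the medium.}
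Let $\ell:=T/\e$ and $\varsigma(x):=T^{-1}e^{-|x|^2/\ell^2}$. We have $\langle x\rangle^{-\beta}=c\int_0^\infty s^{\beta/2-1}e^{-s}e^{-s|x|^2}ds$. Keeping only $s\in[\ell^{-2},2\ell^{-2}]$, we see that the spectral density of $G$ is at least $c\,\ell^{d-\beta}e^{-\ell^2|\xi|^2/4}$. The squared Cameron--Martin norm of $\varsigma$ is therefore at most $CT^{-2}\ell^\beta=C$. Hence the law of $G+\varsigma$ has a density with respect to that of $G$, and this density is bounded in $L^2(\Omega)$. Denoting by $a',L',u'$ the objects associated with $G+\varsigma$, we deduce that $\sup_{0\le t\le T}\E\|u'-u\|\to0$.

\step2{A Wronskian identity.}
Let $v:=(1+L)^{-1}u$ and $v':=(1+L')^{-1}u'$. Since $|a'-a|\le1/T$, the two resolvents differ by $O(1/T)$ as operators from $L^2$ to $H^1$. By polynomial approximation, $\sqrt L(1+L)^{-1}-\sqrt{L'}(1+L')^{-1}$ also tends to $0$ in operator norm. Thus $\E(\|v'-v\|_{H^1}+\|\dot v'-\dot v\|)\to0$ uniformly in $0\le t\le T$. Now
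\[\frac d{dt}\big(\langle\dot v,v'\rangle-\langle v,\dot v'\rangle\big)=\int\nabla\bar v'\cdot(a'-a)\nabla v,\]
and $\langle\dot v,v\rangle-\langle v,\dot v\rangle$ is constant in time. Integrating over $(0,T)$, we obtain
\begin{equation}\label{eq:wr}
\E\int_0^T\!\!\int\nabla\bar v\cdot(a'-a)\nabla v\to0.
\end{equation}

\step3{Conclusion.}
We have $a'\ge a$ everywhere, and $a'-a\ge c_N/T$ on $B_{CT}\setminus A_N$, where $A_N:=\{|G(\frac\cdot\e)|>N\}$. To contradict~\eqref{eq:wr}, it suffices to bound $\E\int_{B_{CT}\setminus A_N}|\nabla v|^2$ from below for some $N$.

By qualitative homogenization, $\sqrt L(1+L)^{-1}u^\circ$ converges almost surely in $L^2$ to a nonzero limit. As $\|\sqrt Lv\|$ is conserved, $\E\|\nabla v\|^2\ge c>0$ for all $t$. This convergence and the exponential decay of the resolvent also show that the initial energy of $v$ outside $B_T$ tends to $0$. By finite speed of propagation, so does its energy outside $B_{CT}$ for $t\le T$.

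Finally, Meyers' estimate for $(1+L)v=u$ and H\"older's inequality give
\[\int_{A_N\cap B_1(x)}|\nabla v|^2\lesssim|A_N\cap B_1(x)|^c\int e^{-c|x-x'|}|u(x')|^2dx'.\]
We integrate over $x$, replace $u$ by the deterministic function $\E u$ up to $o(1)$, and take the expectation. This yields $\E\int_{A_N}|\nabla v|^2\lesssim\mathbb P[|G(0)|>N]^c\|u^\circ\|^2+o(1)$, which is small for large $N$.\qed

\end{document}
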